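# Finite tensor categories of prime dimension in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite tensor category of prime Frobenius–Perron dimension over an algebraically closed field of characteristic zero is pointed and semisimple. This settles in characteristic zero a conjecture stated by Etingof, and extends the Kac–Zhu theorem to quasi-Hopf algebras. More generally, if the group of invertible objects has prime index, the category is pointed or semisimple. We also prove that pivotal or braided finite tensor categories of odd dimension $p^2$ are pointed. The main tool is a trace formula valid in every integral finite tensor category.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic zero. A finite tensor category is *pointed* if all its simple objects are invertible.

### The problem and previous results

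It is conjectured that every finite tensor category of prime Frobenius–Perron dimension is pointed; see Etingof [E, §7]. The following was known.

- Hopf algebras of prime dimension are group algebras (Kac, Zhu [Z]).
- Semisimple categories of dimension $p$, or of odd dimension $p^2$, are pointed (Etingof–Nikshych–Ostrik [ENO, §8]).
- For general categories of prime dimension, Etingof [E, §7] restricted the number and dimensions of the simple objects of a counterexample.
- Non-semisimple Hopf algebras of dimension $p^2$ are Taft algebras (Ng [N1]).
- Hopf algebras of dimension $pq$, for distinct primes $p$ and $q$, are semisimple. This was proved very recently by Zhen, Liu and Yu [ZLY].

The proofs for Hopf algebras use the dual Hopf algebra, which a general tensor category does not have. To my knowledge, the conjecture has remained open without semisimplicity or a fiber functor.

### New results

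**Theorem A.** *A finite tensor category of prime Frobenius–Perron dimension $p$ is equivalent to $\mathrm{Vec}^{\omega}_{\mathbb Z/p}$ for some 3-cocycle $\omega$. In particular, every quasi-Hopf algebra of prime dimension is commutative and semisimple.*

**Theorem B.** *Let $G$ be the group of isomorphism classes of invertible objects of a finite tensor category $\mathcal C$. If $\operatorname{FPdim}(\mathcal C)/|G|$ is a prime number, then $\mathcal C$ is pointed or semisimple.*

The group $G$ is arbitrary, and the prime may divide $|G|$. Theorem B appears to be new even for Hopf algebras. It contains the theorem of [ZLY] for odd $pq$; see Corollary 5.3.

**Theorem C.** *Let $\operatorname{FPdim}(\mathcal C)=p^2$, with $p$ an odd prime. Suppose that $\mathcal C$ has a nontrivial invertible object, or that its double dual functor is isomorphic to the identity as a linear functor. (The latter holds if $\mathcal C$ is pivotal or braided.) Then $\mathcal C$ is pointed.*

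All three rest on the following substitute for the dual Hopf algebra.

**Theorem D.** *Let $\mathcal C$ be an integral finite tensor category of dimension $n$. Its Grothendieck ring has an $n$-dimensional representation $W$ over $k$ such that:*

1. *$\operatorname{Tr}_W[V]\in n\mathbb Z_{\ge0}$ for every object $V$;*
2. *the Grothendieck group of projective objects, tensored with $k$, is a subquotient of $W$.*

The conjecture in [E] is also posed in positive characteristic. That case is not treated here.

### Method and credit

Our method resembles an argument in Sebbag's work on non-semisimple near-group categories [S]. He uses a projective object $Q$ that absorbs tensor products: $X\otimes Q\cong\omega_Q(X)\otimes_k Q$. Absorption turns a commutation isomorphism, in his case the double braiding, into a linear operator. The decomposition of $Q\otimes Q$ then imposes a quadratic equation on that operator, which he combines with dimension counts.

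We work with the regular projective object $R$, which absorbs tensor products in any integral category. In place of a braiding, we use the commutation of left and right tensor multiplication. The decomposition $R\otimes R\cong R^{\oplus n}$ gives an equation $\rho^2=n\rho$, and Theorem D follows.

The trace identity in Proposition 3.2 is modelled on the secondary traces of Ben-Zvi and Nadler [BN]. Their theorem assumes 2-dualizability, so we give a direct proof. For Hopf algebras, Theorem D(1) is [ZLY, Lemma 2.1]. The passage from divisibility of traces to a congruence and then an inequality is the argument of [ZLY], and is also close to Hanaki and Uno's treatment of association schemes of prime order [HU]. The new ingredients are Theorem D, the integrality statement in Proposition 5.2, and the argument of Section 6.

## 2. Preliminaries

Let $\mathcal C$ be a finite tensor category, which we may assume strict. **Juxtaposition denotes the tensor product, and $\circ$ denotes composition.** Thus $XY=X\otimes Y$ and $Vf=\mathrm{id}_V\otimes f$.

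Write $d=\operatorname{FPdim}$, and let $\operatorname{Irr}$ be the set of isomorphism classes of simple objects. Let $P(X)$ and $I(X)$ be the projective cover and injective hull of $X$. Put
$$n=\operatorname{FPdim}(\mathcal C)=\sum_{X\in \operatorname{Irr}}d(X)\,d(P(X)).$$

Let $\mathrm{Gr}$ be the Grothendieck ring, with classes $[V]$. Let $K$ be the rational Grothendieck group of projective objects, with classes $\langle P\rangle$. It is a $\mathrm{Gr}$-bimodule with basis $\{\langle P(X)\rangle\}$. The category is *integral* if $d$ takes integer values on objects.

We use the following standard facts from [EGNO].

- **(F1)** The tensor product is exact. Projective objects form a tensor ideal and coincide with injective objects. The category is semisimple if and only if $\mathbf 1$ is projective. Objects of dimension $1$ are invertible. (§§4.2, 4.5, 6.1.)
- **(F2)** The element $\mathbf R=\sum_X d(X)\langle P(X)\rangle$ of $\mathbb R\otimes K$ satisfies $[V]\mathbf R=\mathbf R[V]=d(V)\mathbf R$. (§6.1.)
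- **(F3)** If $\mathcal D$ is a tensor subcategory, then $n/\operatorname{FPdim}(\mathcal D)$ is an algebraic integer. In particular, so is $n/|G|$. (Theorem 7.17.6.)
- **(F4)** $\operatorname{Ext}^1(\mathbf 1,\mathbf 1)=0$. Hence $|\operatorname{Irr}|\geq 2$ if $n>1$. (Theorem 4.4.1.)

The following standard argument reduces our theorems to the integral case.

**Lemma 2.1.** *Suppose $n\in\mathbb Z$ and $\mathcal C$ is not integral. Then $n\ge4$ and $2|G|$ divides $n$. If $n=2|G|$, then $\mathcal C$ is semisimple.*

*Proof.* We have $n=\sum_{X,Y}[P(X):Y]\,d(X)d(Y)$. Every Galois automorphism $\sigma$ fixes $n$ and satisfies $|\sigma d(X)|\le d(X)$. Hence $\sigma$ fixes $d(X)d(Y)$ whenever $[P(X):Y]\neq0$. In particular $d(X)^2\in\mathbb Z$, and the sign $s(X)=\sigma d(X)/d(X)$ is constant on blocks.

Applying $\sigma$ to $d(X)d(Y)=\sum_Z[XY:Z]d(Z)$ shows that $s(Z)=s(X)s(Y)$ whenever $[XY:Z]\ne0$. So $s$ defines a grading $\mathcal C=\mathcal C_+\oplus\mathcal C_-$, with all invertible objects in $\mathcal C_+$.

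Choose $\sigma$ and $X_0$ with $s(X_0)=-1$. By (F2), $[X_0]\mathbf R_+=d(X_0)\mathbf R_-$. Therefore
$$\operatorname{FPdim}(\mathcal C_+)=d(\mathbf R_+)=d(\mathbf R_-)=n/2.$$
This number is at least $d(X_0)^2\geq2$, and it is divisible by $|G|$ by (F3). It is also at least $|G|\,d(P(\mathbf 1))$, so $n=2|G|$ forces $P(\mathbf 1)=\mathbf 1$. ∎

**From now on $\mathcal C$ is integral.** Define
$$R=\bigoplus_{X\in\operatorname{Irr}}P(X)^{\oplus d(X)},\qquad \omega=\operatorname{Hom}(R,-),\qquad D(X)=d(I(X)).$$
Then $d(R)=n$ and $\dim\omega(V)=d(V)$. By (F2), $VR\cong RV\cong R^{\oplus d(V)}$. Since $[R:X]=\dim\operatorname{Hom}(R,I(X))$, we also have
$$[R]=\sum_{X\in\operatorname{Irr}}D(X)[X].\tag{1}$$

## 3. The trace formula

We first make absorption natural in the object absorbed; compare [EGNO, §6.1].

**Lemma 3.1.** *There is a morphism $\delta:R\to RR$ with the following property. For every object $X$ and every basis $(x_j)$ of $\omega(X)$, the morphisms $x_jR\circ\delta$ define an isomorphism $R^{\oplus d(X)}\to XR$. Consequently, for all $X$ and $Y$, the map*
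$$\operatorname{Hom}(R,X)\otimes_k\operatorname{Hom}(Y,R)\to\operatorname{Hom}(Y,XR),\qquad x\otimes y\mapsto xR\circ\delta\circ y\tag{2}$$
*is bijective.*

*Proof.* The functor $\omega$ identifies $\mathcal C$ with the finite-dimensional modules over the $n$-dimensional algebra $A=\operatorname{End}(R)^{\mathrm{op}}$. The exact functor $X\mapsto XR$ becomes $N\otimes_A-$, where $N=\omega(RR)$ is a bimodule of dimension $n^2$.

The simple bimodules are $\operatorname{Hom}_k(\omega(X),\omega(Y))$ for $X,Y\in\operatorname{Irr}$. We have
$$\operatorname{Hom}_{A\text{-}A}\bigl(N,\operatorname{Hom}_k(\omega(X),\omega(Y))\bigr)\cong\operatorname{Hom}(XR,Y).$$
This space has dimension $d(X)d(Y)$, which is the dimension of the simple bimodule itself. So $N$ has the same top as the free bimodule $A\otimes_kA$, and is therefore a quotient of it. By dimension, $N\cong A\otimes_kA$.

We obtain a natural isomorphism $\eta_X:\omega(X)\otimes_kR\to XR$. Put $\delta=\eta_R(\mathrm{id}_R\otimes-)$. Naturality gives $\eta_X(x\otimes-)=xR\circ\delta$. ∎

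### Two trace spaces

For objects $M$ and $V$, define
$$T(M)=\Bigl(\bigoplus_P\operatorname{Hom}(P,PM)\Bigr)\Big/\!\sim,\qquad U(V)=\Bigl(\bigoplus_P\operatorname{Hom}(VP,P)\Bigr)\Big/\!\sim,$$
where $P$ runs over projective objects. Classes are denoted by braces. The relations are
$$\{f\circ s\}=\{sM\circ f\}\ \text{ in }T(M),\qquad \{s\circ h\}=\{h\circ Vs\}\ \text{ in }U(V),$$
for all $s:P\to P'$, $f:P'\to PM$ and $h:VP'\to P$.

Suppose $\mathrm{id}_P=\sum_j\iota_j\circ\pi_j$, where $\pi_j:P\to P_j$ and $\iota_j:P_j\to P$ with $P_j$ projective. For $f:P\to PM$ and $h:VP\to P$, the relations give
$$\{f\}=\sum_j\{\pi_jM\circ f\circ\iota_j\},\qquad \{h\}=\sum_j\{\pi_j\circ h\circ V\iota_j\}.\tag{3}$$
Every projective is a summand of a multiple of $R$. So both spaces are spanned by classes with $P=R$, and they are finite-dimensional.

Define operators
$$\lambda_V\{f\}=\{Vf\}\ \text{ on }T(M),\qquad \rho_M\{h\}=\{hM\}\ \text{ on }U(V).$$
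They respect the relations, and satisfy $\lambda_V\lambda_{V'}=\lambda_{VV'}$ and $\rho_{M'}\rho_M=\rho_{MM'}$.

They are also additive on exact sequences. Indeed, let $0\to V'\xrightarrow{i}V\xrightarrow{j}V''\to0$ be exact, and let $f:P\to PM$. Since $V''P$ is projective, there is a splitting $VP=V'P\oplus V''P$ with $\iota_1=iP$ and $\pi_2=jP$. Then
$$\pi_1M\circ Vf\circ\iota_1=V'f,\qquad \pi_2M\circ Vf\circ\iota_2=V''f.$$
By (3), $\lambda_V=\lambda_{V'}+\lambda_{V''}$. The argument for $\rho$ is symmetric.

Thus $T(M)$ is a left $\mathrm{Gr}$-module and $U(V)$ is a right $\mathrm{Gr}$-module. Since $[R]^2=n[R]$,
$$\rho_R^2=n\rho_R\quad\text{on }U(V).\tag{4}$$

**Proposition 3.2.** *The space $T(R)$ has dimension $n$, and for every object $V$,*
$$\operatorname{Tr}\bigl(\lambda_V\mid T(R)\bigr)=\operatorname{Tr}\bigl(\rho_R\mid U(V)\bigr).$$

*Proof.* Let $E=\operatorname{End}(R)$. By (2), there is a linear map
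$$T(R)\to E,\qquad \{xR\circ\delta\circ y\}\mapsto y\circ x.$$
It is well defined: for $f=xR\circ\delta\circ y$, both $f\circ s$ and $sR\circ f$ are sent to $y\circ s\circ x$. Its inverse is $b\mapsto\{\delta\circ b\}$. Hence $\dim T(R)=n$.

Using (2) again, write
$$V\delta=\sum_i u_iR\circ\delta\circ v_i,\qquad u_i:R\to VR,\quad v_i:VR\to R.\tag{5}$$
Under the identification $T(R)=E$, the operator $\lambda_V$ is
$$b\longmapsto\sum_i v_i\circ Vb\circ u_i.\tag{6}$$

We now compute $\rho_R$. For $h:VP\to P$, let $\tau_i(h)$ be the trace of the operator $x\mapsto h\circ Vx\circ u_i$ on $\omega(P)$. Cyclicity of the ordinary trace gives $\tau_i(s\circ h)=\tau_i(h\circ Vs)$. So $\tau_i$ is a linear form on $U(V)$.

Let $(b_j)$ be a basis of $E$, with dual basis $(b_j^*)$. By Lemma 3.1, the morphisms $\iota_j=b_jR\circ\delta$ decompose $RR$ into $n$ copies of $R$. The corresponding projections satisfy
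$$\pi_j\circ bR\circ\delta=b_j^*(b)\,\mathrm{id}_R\qquad(b\in E).$$
For $h:VR\to R$, equations (3) and (5) give
$$
\begin{aligned}
\rho_R\{h\}&=\sum_j\{\pi_j\circ hR\circ Vb_jR\circ V\delta\}\\
&=\sum_{i,j}\{\pi_j\circ(h\circ Vb_j\circ u_i)R\circ\delta\circ v_i\}\\
&=\sum_{i,j}b_j^*(h\circ Vb_j\circ u_i)\,\{v_i\}
=\sum_i\tau_i(h)\,\{v_i\}.
\end{aligned}
$$
These classes $\{h\}$ span $U(V)$. Hence $\operatorname{Tr}\rho_R=\sum_i\tau_i(v_i)$, which is the trace of (6). ∎

**Proof of Theorem D.** Take $W=T(R)$. By Proposition 3.2 and (4),
$$\operatorname{Tr}_W[V]=n\cdot\operatorname{rank}\bigl(\rho_R\mid U(V)\bigr).\tag{7}$$
This proves the first assertion.

For the second, choose an epimorphism $\varepsilon:R\to\mathbf 1$. The map $T(R)\to T(\mathbf 1)$ given by $\{f\}\mapsto\{P\varepsilon\circ f\}$ is $\mathrm{Gr}$-linear. It is surjective because each $P$ is projective.

The map $k\otimes K\to T(\mathbf 1)$ given by $\langle P\rangle\mapsto\{\mathrm{id}_P\}$ is also $\mathrm{Gr}$-linear. For simple $X$, the trace of $f\in\operatorname{End}(P)$ on $\operatorname{Hom}(P,X)$ defines a linear form on $T(\mathbf 1)$. Its value on $\{\mathrm{id}_{P(Y)}\}$ is $1$ if $Y=X$ and $0$ otherwise. So this second map is injective. ∎

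## 4. Prime dimension

**Lemma 4.1.** *Let $N$ be a power of a prime $p$, and let $a$ be an operator on an $N$-dimensional space. Suppose its eigenvalues are algebraic integers and $\operatorname{Tr}(a^m)\in N\mathbb Z$ for all $m\geq1$. Then all its eigenvalues are congruent modulo any prime $\mathfrak p$ above $p$.*

*Proof.* Let $\mathcal O$ be the ring of integers of a number field containing the eigenvalues, and put $t=v_{\mathfrak p}(N)$. Choose $m\ge t$ divisible by $|(\mathcal O/\mathfrak p^t)^\times|$.

Fix an eigenvalue $\mu$. Let $c<N$ be the number of eigenvalues, counted with multiplicity, that are not congruent to $\mu$. Then $\operatorname{Tr}((a-\mu)^m)\equiv c\pmod{\mathfrak p^t}$. By the binomial theorem this trace lies in $N\mathcal O$. Thus $N\mid c$, and so $c=0$. ∎

For a subquotient $M$ of the left $\mathrm{Gr}_{\mathbb Q}$-module $K$, define
$$\Delta_M(V)=d(V)\dim M-\operatorname{Tr}_M[V].$$
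This is additive in both $V$ and $M$, and $\Delta_M(\mathbf 1)=0$.

**Lemma 4.2.** *Suppose $n$ is a power of $p$. Put $r=|\operatorname{Irr}|$, and let $X$ be simple.*

1. *$\Delta_M(X)\in p\mathbb Z_{\ge0}$. If $\Delta_M(X)=0$, then $[X]$ acts on $M$ as the scalar $d(X)$.*
2. *$\Delta_K(X)\geq p$ if $X\ne\mathbf 1$.*
3. *$\sum_{X\neq\mathbf 1}D(X)\Delta_K(X)=(r-1)n$.*

*Proof.* In the basis $\langle P(Y)\rangle/d(P(Y))$ of $K$, the element $[X]/d(X)$ acts by a nonnegative matrix with column sums $1$. So it has eigenvalue $1$, all its eigenvalues have modulus at most $1$, and its powers are bounded.

It follows that the rational number $\Delta_M(X)$ is nonnegative. If it vanishes, then $[X]/d(X)$ is unipotent on $M$ with bounded powers, so it is the identity on $M$.

The ring $\mathrm{Gr}$ is finite over $\mathbb Z$, so the eigenvalues of $[X]$ on $W$ are algebraic integers. By Theorem D and Lemma 4.1, all its eigenvalues on $K$ are congruent to $d(X)$ modulo $\mathfrak p$. Hence $\Delta_M(X)\in\mathfrak p\cap\mathbb Q=p\mathbb Z$. This proves the first assertion.

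The diagonal entry of $[X]$ at $P(\mathbf 1)$ is $\dim\operatorname{Hom}(XP(\mathbf 1),\mathbf 1)$. By duality it is zero for $X\neq\mathbf 1$. So $[X]$ is not the scalar $d(X)$ on $K$, which proves the second assertion.

Finally, $[R]\langle P\rangle=d(P)\langle R\rangle$, so $\operatorname{Tr}_K[R]=n$. Thus $\Delta_K(R)=(r-1)n$, and equation (1) gives the third assertion. ∎

**Proof of Theorem A.** By Lemma 2.1 the category is integral, and by (F4) we have $r\geq2$. Lemma 4.2 with $n=p$ gives
$$\sum_{X\ne\mathbf 1}D(X)\le r-1.$$
Hence $D(X)=1$ for every simple $X\neq\mathbf 1$. Each such $X$ is therefore invertible and projective. It follows that $\mathbf 1$ is projective. So $\mathcal C$ is semisimple and pointed with $p$ simple objects, that is, $\mathcal C\simeq\mathrm{Vec}^\omega_{\mathbb Z/p}$.

The last assertion follows because $\operatorname{FPdim}(\operatorname{Rep}H)=\dim H$ for a quasi-Hopf algebra $H$. ∎

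## 5. Prime index

Let $g\not\cong\mathbf 1$ be invertible. Its action on $W$ has finite order, and it is nontrivial because $gP(\mathbf 1)=P(g)$. So its trace is a sum of $n$ roots of unity that are not all $1$. This trace lies in $n\mathbb Z_{\geq0}$, so it vanishes. By (7),
$$\operatorname{Tr}_W[g]=0\qquad\text{and}\qquad\rho_R=0\ \text{ on }U(g).\tag{8}$$

For an endomorphism $u$ of an object $Z$, put $\operatorname{tr}(u)=\operatorname{Tr}\omega(u)$. This is a cyclic trace. If $Z=\bigoplus_cZ_c$ is the decomposition into generalized eigenobjects of $u$, then $\operatorname{tr}(u)=\sum_c c\,d(Z_c)$. Consequently $\operatorname{tr}(uM)=d(M)\operatorname{tr}(u)$ for every object $M$.

**Lemma 5.1.** *Let $g\not\cong\mathbf 1$ be invertible. For any objects $X,Y$ and morphisms $f:X\to Xg$ and $h:gY\to Y$, we have $\operatorname{tr}(Xh\circ fY)=0$.*

*Proof.* Fix $f$, and put $\phi(h)=\operatorname{tr}(Xh\circ fY)$ for varying $Y$ and $h$. For $s:P\to P'$ and $h':gP'\to P$, cyclicity gives
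$$\phi(s\circ h')=\operatorname{tr}(Xh'\circ fP'\circ Xs)=\operatorname{tr}(Xh'\circ Xgs\circ fP)=\phi(h'\circ gs).$$
So $\phi$ defines a linear form on $U(g)$.

The object $YR$ is projective, and $\{hRR\}=\rho_R\{hR\}=0$ by (8). Thus $n^2\phi(h)=\phi(hRR)=0$. ∎

The group $G\times G$ acts on $\operatorname{Irr}$ by left and right multiplication. We call its orbits *double cosets*.

**Proposition 5.2.** *Let $O$ be a double coset, and let $c=\sum_{X\in O}d(X)[X]$. Then $c^m\in|G|^{m-1}\mathrm{Gr}$ for all $m\geq1$.*

*Proof.* The group $G^{m-1}$ acts on $O^m$ by
$$(g_1,\dots,g_{m-1})\cdot(X_i)_i=(g_{i-1}X_ig_i^{-1})_i,\qquad g_0=g_m=\mathbf 1.$$
The isomorphism class of $Z=X_1\cdots X_m$ is constant on each orbit. An orbit with stabilizer $S$ contributes $|G|^{m-1}d(Z)[Z]/|S|$ to $c^m$. So it suffices to show that $|S|$ divides $d(Z)[Z:L]$ for each simple $L$.

Let $\mathbf g\in S$. Choose objects $g_i$ and $\bar g_i$ representing its entries and their inverses, with $g_0=\bar g_m=\mathbf 1$. Choose isomorphisms
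$$\gamma_i:\mathbf 1\to\bar g_ig_i,\qquad \varphi_i:g_{i-1}X_i\bar g_i\to X_i.$$
Define an automorphism of $Z$ by
$$u_{\mathbf g}=(\varphi_1\otimes\cdots\otimes\varphi_m)\circ(X_1\gamma_1X_2\cdots\gamma_{m-1}X_m).$$
By Schur's lemma, it is independent of all choices up to a nonzero scalar.

By the interchange law, $u_{\mathbf g'}\circ u_{\mathbf g}$ has the same form for the element $\mathbf g'\mathbf g$. The corresponding isomorphisms are
$$(\bar g_i\gamma_i'g_i)\circ\gamma_i\qquad\text{and}\qquad\varphi_i'\circ(g'_{i-1}\varphi_i\bar g_i').$$
Hence $\mathbf g\mapsto u_{\mathbf g}$ is a projective representation of $S$ on $Z$.

Suppose $g_i\not\cong\mathbf 1$ for some $i$. Put $X=X_1\cdots X_i$ and $Y=X_{i+1}\cdots X_m$. Grouping the factors on either side of $\gamma_i$ gives
$$u_{\mathbf g}=(f_0\otimes h)\circ X\gamma_iY$$
for some $f_0:X\bar g_i\to X$ and $h:g_iY\to Y$. This equals $Xh\circ fY$, where $f=f_0g_i\circ X\gamma_i$. By Lemma 5.1, $\operatorname{tr}(u_{\mathbf g})=0$.

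Now let $S$ act by conjugation on
$$\operatorname{Hom}_k\bigl(\omega(Z),\operatorname{Hom}(P(L),Z)\bigr).$$
The scalars cancel, so this is a linear representation. Its character at $\mathbf g$ is a multiple of $\operatorname{tr}(u_{\mathbf g^{-1}})$, so it vanishes for $\mathbf g\ne1$. Therefore $|S|$ divides its dimension, which is $d(Z)[Z:L]$. ∎

**Proof of Theorem B.** Put $q=n/|G|$. If $\mathcal C$ is not integral, Lemma 2.1 gives $q=2$ and shows that $\mathcal C$ is semisimple. So assume that $\mathcal C$ is integral.

Let $O_1=G,O_2,\dots,O_t$ be the double cosets, and put
$$a_i=\frac1{|G|}\sum_{X\in O_i}d(X)[X].$$
Then $e=a_1$ is an idempotent and $ea_i=a_i=a_ie$. By (8), $\dim eW=\operatorname{Tr}_W(e)=q$.

*A congruence.* By Proposition 5.2, all powers of $a_i$ lie in the lattice $|G|^{-1}\mathrm{Gr}$. So $a_i$ is integral over $\mathbb Z$, and Theorem D gives
$$\operatorname{Tr}_{eW}(a_i^m)=\operatorname{Tr}_{W}(a_i^m)\in q\mathbb Z\qquad(m\geq1).$$
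By Lemma 4.1, the eigenvalues of $a_i$ on $eW$ are all congruent modulo a prime $\mathfrak q$ above $q$.

*An inequality.* Let $B\subseteq eK$ be the space of $G\times G$-invariants in $K$. It has basis $\Pi_j=\sum_{X\in O_j}\langle P(X)\rangle$ and is stable under each $a_i$. By Theorem D, $k\otimes B$ is a subquotient of $eW$ for these operators. For $a$ in the span of the $a_i$, put
$$\Delta(a)=t\,d(a)-\operatorname{Tr}_B(a).$$
Then $\Delta(a_1)=0$.

Fix $i\geq2$. In the basis $\Pi_j/d(\Pi_j)$, the element $a_i/d(a_i)$ acts by a nonnegative rational matrix with column sums $1$. Its first diagonal entry is zero, because $\operatorname{Hom}(XP(g),\mathbf 1)=0$ when $X$ is simple and non-invertible and $g\in G$.

So $d(a_i)$ is an eigenvalue of $a_i$ on $B$, and $\Delta(a_i)$ is a positive rational number. By the congruence it lies in $\mathfrak q$. Hence
$$\Delta(a_i)\geq q\qquad(i\geq2).$$

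*The dimension count.* For $X\in O_i$, put $\kappa_i=D(X)/d(X)\geq1$. This does not depend on $X$. By (1), $[R]/|G|=\sum_i\kappa_ia_i$. Since $\langle R\rangle\in B$, we have $\operatorname{Tr}_B[R]=n$. Therefore
$$(t-1)q=\sum_{i\geq2}\kappa_i\Delta(a_i)\geq q\sum_{i\geq2}\kappa_i.$$
So $\kappa_i=1$ for all $i\geq2$. Every non-invertible simple object $X$ is thus injective, and
$$[P(\mathbf 1):X]=\dim\operatorname{Hom}(P(\mathbf 1),X)=0.$$

Let $\mathcal D$ be the tensor subcategory of objects whose composition factors are all invertible. It contains every $P(g)=gP(\mathbf 1)$, so $\operatorname{FPdim}(\mathcal D)=|G|\,d(P(\mathbf 1))$. By (F3), $d(P(\mathbf 1))$ is $1$ or $q$.

In the first case $\mathcal C$ is semisimple. In the second, the invertible objects account for the whole sum defining $n$, so $\mathcal C$ is pointed. ∎

**Corollary 5.3.**

1. *If $H$ is a finite-dimensional Hopf algebra and $\dim H/|G(H)|$ is prime, then $H$ is pointed or semisimple.*
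2. *Let $p\neq q$ be primes. A finite tensor category of dimension $pq$ with a nontrivial invertible object is semisimple.*

*Proof.* For the first assertion, apply Theorem B to $H$-comodules. Cosemisimplicity implies semisimplicity by [LR].

For the second, $|G|$ divides $pq$, and the case $|G|=pq$ is clear. So we may assume $|G|=p$. Etingof and Gelaki [EG1, EG2] proved that a pointed finite tensor category with a prime number $p$ of simple objects has dimension a power of $p$. So $\mathcal C$ is not pointed, and Theorem B shows that it is semisimple. ∎

If $H$ were a non-semisimple Hopf algebra of odd dimension $pq$, then $H$ or $H^*$ would be non-unimodular [N2, Lemma 2.1]. It would then have a nontrivial one-dimensional representation. Thus Corollary 5.3 recovers the theorem of [ZLY].

## 6. Dimension $p^2$

**Proof of Theorem C.** By Lemma 2.1, $\mathcal C$ is integral. Semisimple categories of odd dimension $p^2$ are pointed [ENO, Proposition 8.32], so assume that $\mathcal C$ is not semisimple. Then $|G|\in\{1,p\}$. If $|G|=p$, Theorem B applies.

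It remains to exclude the case where $G$ is trivial and the double dual is isomorphic to the identity. We use two results of Etingof and Ostrik.

- The socle of $P(X)$ is a double dual of $X$ tensored with an invertible object [EGNO, §6.4]. In our situation this gives $I(X)\cong P(X)$.
- A non-semisimple finite tensor category whose double dual is isomorphic to the identity as an additive functor has singular Cartan matrix [EGNO, Theorem 6.6.1]. So the map $K\to\mathrm{Gr}_{\mathbb Q}$, $\langle P\rangle\mapsto[P]$, has nonzero kernel.

Put $r=|\operatorname{Irr}|\geq2$ and $K^0=\ker(d:K\to\mathbb Q)$.

*Step 1: dimensions of projectives.* Let $P$ be projective. The class $\langle PV\rangle$ depends only on $[V]$. So $[P]$ annihilates the kernel of $K\to\mathrm{Gr}_{\mathbb Q}$, and it has both $0$ and $d(P)$ as eigenvalues on $K$. By Theorem D and Lemma 4.1, $p\mid d(P)$.

Lemma 4.2 now forces
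$$D(X)=\Delta_K(X)=p\qquad(X\in\operatorname{Irr},\ X\neq\mathbf 1).\tag{9}$$
Write $D(\mathbf 1)=pm$. The formula for $n$ becomes
$$p=m+\sum_{X\neq\mathbf 1}d(X).\tag{10}$$

Let $\mu=\min_{X\ne\mathbf 1}d(X)\geq2$. For $X\neq\mathbf 1$ we have $r\,d(X)-p=\operatorname{Tr}_K[X]\geq0$. As $p$ is prime, this gives $r\mu>p$. By (10), $m<\mu$.

*Step 2: projectives have trace zero on $K^0$.* Let $\ell_Y$ be the number of composition factors of $P(Y)$ other than $\mathbf 1$, counted with multiplicity. Then
$$\ell_Y\le D(Y)/\mu<rD(Y)/p.$$
So $\ell_Y\le r-1$ for $Y\neq\mathbf 1$, and $\ell_{\mathbf 1}<rm$.

Counting the nontrivial composition factors of $R$ by (1) and (9) gives $\sum_Yd(Y)\ell_Y=(r-1)p$. Using (10), we get
$$\sum_{Y\ne\mathbf 1}d(Y)(r-1-\ell_Y)=\ell_{\mathbf 1}-(r-1)m<m<\mu.$$
Each term on the left is either zero or at least $\mu$, so all of them vanish. Thus $p\ell_Y=(r-1)D(Y)$ for every $Y$, including $Y=\mathbf 1$.

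By (9), $\Delta_K(P(Y))=p\ell_Y$. Hence $\operatorname{Tr}_K[P]=d(P)$ for every projective $P$. Equivalently, $\operatorname{Tr}_{K^0}[P]=0$.

*Step 3: $K^0$ is a simple $\mathrm{Gr}_{\mathbb Q}$-module.* Let $M_1,\dots,M_s$ be its composition factors, listed with multiplicity. By (9) and Lemma 4.2, for each simple $X\neq\mathbf 1$ exactly one of the numbers $\Delta_{M_j}(X)$ equals $p$, and the others vanish. This partitions the nontrivial simple objects into sets $\Sigma_1,\dots,\Sigma_s$.

Each $\Sigma_j$ is nonempty, because $[R]$ annihilates $K^0$ and so $\Delta_{M_j}(R)>0$.

Suppose $s\geq2$. For $j=1,2$, choose $X_j\in\Sigma_j$ of minimal dimension $d_j$. By Lemma 4.2, $X_2$ acts on $M_1$ as the scalar $d_2$. Hence $\Delta_{M_1}(X_1X_2)=pd_2$, so $X_1X_2$ has $d_2$ composition factors in $\Sigma_1$. Similarly it has $d_1$ composition factors in $\Sigma_2$. Comparing dimensions gives $d_1d_2\geq2d_1d_2$, which is absurd.

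*Step 4: the contradiction.* The classes of projective objects span a two-sided ideal $J$ of $\mathrm{Gr}_{\mathbb Q}$. By Step 3, the image of $\mathrm{Gr}_{\mathbb Q}$ in $\operatorname{End}(K^0)$ is a simple algebra. By Step 2, the image of $J$ does not contain the identity. Therefore $JK^0=0$.

Fix a simple $X\neq\mathbf 1$. Then $p\langle P(X)\rangle-\langle R\rangle\in K^0$, so
$$p\,\langle P(Y)P(X)\rangle=\langle P(Y)R\rangle\qquad\text{for all }Y\in\operatorname{Irr}.$$
Since $\dim\operatorname{Hom}(P(Y)V,\mathbf 1)=[V^*:Y]$, this implies $p[P(X)]=[R]$ in $\mathrm{Gr}$. By (1) and (9), $[P(X):X]=1$.

But $X$ is both the head and the socle of $P(X)$. So $P(X)=X$ and $d(X)=p$, contradicting (10). ∎
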